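\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\Rb}{\mathbb R}
\newcommand{\Cb}{\mathbb C}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Kb}{\mathbb K}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\GG}{\mathsf G}
\newcommand{\Ksf}{\mathsf K}
\newcommand{\Osf}{\mathsf O}
\newcommand{\Psf}{\mathsf P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\ip}[1]{\langle #1\rangle}
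\newcommand{\norm}[1]{\|#1\|}

\begin{document}

\title[Sharp bounds for transverse subgroups]{Sharp growth and dimension bounds for transverse subgroups of $\mathsf O(p,q)$, $\mathsf U(p,q)$ and $\mathsf{Sp}(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large a $\Psf_1$-Anosov subgroup of $\Osf(p,q)$, $p\ge q$, can be. Its critical exponent is at most $p-1$, with equality only for lattices in $\Osf(p,1)\times\Osf(q-1)$. Its limit set is either a Lipschitz $(p-1)$-sphere or has Hausdorff dimension less than $p-1$. The upper bounds were known for groups which are convex cocompact in pseudo-Riemannian hyperbolic space. We assume neither convexity nor irreducibility. The growth bound holds for all transverse groups, and we prove it, together with its rigidity, over the real numbers, the complex numbers and the quaternions. We deduce a sharp lower bound for the bottom of the spectrum of the associated locally symmetric spaces.
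\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The critical exponent of a discrete subgroup of $\Osf(p,1)$ is at most $p-1$, the dimension of the sphere at infinity. If the limit set is a proper subset of this sphere, then an area argument shows that the Poincar\'e series converges at $p-1$. If the group is also geometrically finite, then Sullivan \cite{Sul2} and Tukia \cite{Tuk} showed that its limit set has Hausdorff dimension less than $p-1$.

In this paper, we solve the corresponding extremal problem for Anosov subgroups of $\Osf(p,q)$, where $p\ge q\ge2$. Their limit sets lie in the space of isotropic lines, which has dimension $p+q-2$. Glorieux and Monclair \cite{GM} showed that the bound $p-1$ persists for the $\Hyp^{p,q-1}$-convex cocompact groups of Danciger, Gu\'eritaud and Kassel \cite{DGK1,DGK2}, and raised the question of rigidity. Mazzoli and Viaggi \cite{MV} answered it for fundamental groups of closed $p$-manifolds. The convex cocompact groups are the Anosov groups for which any three limit points span a subspace of signature $(2,1)$, a condition which confines the limit set to a Lipschitz graph over $S^{p-1}$. In a general Anosov limit set both signatures $(2,1)$ and $(1,2)$ occur, and there is no convex hull or spacelike submanifold to work with. We show that the bound and its rigidity hold all the same.

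\medskip

Let $\Kb$ be $\Rb$, $\Cb$ or the quaternions $\Hb$, and let $d:=\dim_\Rb\Kb$. Let $\GG$ be the isometry group of a Hermitian form of signature $(p,q)$ on $\Kb^{p+q}$, so $\GG$ is $\Osf(p,q)$, $\mathsf U(p,q)$ or $\mathsf{Sp}(p,q)$. For $g\in\GG$, let $\kappa_1(g)\ge\dots\ge\kappa_q(g)\ge0$ be the logarithms of the $q$ largest singular values of $g$. A subgroup $\Gamma\subset\GG$ is \emph{$\Psf_1$-divergent} if $\kappa_1-\kappa_2$ is a proper function on $\Gamma$. It then has a limit set $\Lambda(\Gamma)$ in the space $\Fc$ of isotropic lines, and it is \emph{$\Psf_1$-transverse} if distinct limit points are never orthogonal. All subgroups of $\Psf_1$-Anosov and relatively $\Psf_1$-Anosov groups are $\Psf_1$-transverse.

Let $\delta_1(\Gamma)$ and $\delta_X(\Gamma)$ be the critical exponents of
$$
\sum_{\gamma\in\Gamma}e^{-s\kappa_1(\gamma)}\quad\text{and}\quad\sum_{\gamma\in\Gamma}e^{-s|\kappa(\gamma)|},\qquad\text{where } |\kappa|^2=\kappa_1^2+\dots+\kappa_q^2 .
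$$
The second is the critical exponent for the action on the symmetric space $X$ of $\GG$, and $\delta_X(\Gamma)\le\delta_1(\Gamma)$.

We call $\Gamma$ \emph{standard} if it preserves a subspace of signature $(p,1)$ or, when $p=q$, of signature $(1,p)$. The orthogonal complement of this subspace is definite, so a discrete standard group acts properly on the hyperbolic space $\Hyp^p_\Kb$. If it acts as a lattice, then both exponents are equal to
$$
h:=d(p+1)-2,
$$
that is, to $p-1$, $2p$ or $4p+2$. Our first result says that no transverse group grows faster.

\begin{theorem}[see Theorems \ref{thm:growth} and \ref{thm:rigidity}]\label{thm:main}
If $\Gamma\subset\GG$ is a non-elementary $\Psf_1$-transverse subgroup, then there exists $C>0$ such that
$$
\#\{\gamma\in\Gamma:\kappa_1(\gamma)\le T\}\le Ce^{hT}
$$
for all $T\ge 0$. Moreover, if $\sum_{\gamma\in\Gamma}e^{-h\kappa_1(\gamma)}=+\infty$, then $\Gamma$ is standard.
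\end{theorem}

\begin{corollary}[see Corollary \ref{cor:equality}]
If $\Gamma\subset\GG$ is non-elementary and $\Psf_1$-Anosov, or relatively $\Psf_1$-Anosov, then $\delta_X(\Gamma)\le\delta_1(\Gamma)\le h$. Either exponent equals $h$ if and only if $\Gamma$ is standard and acts on $\Hyp^p_\Kb$ as a lattice.
\end{corollary}

In the real case we obtain the optimal bound on the Hausdorff dimension of the conical limit set $\Lambda^{\rm con}(\Gamma)$, and an analogue of the Sullivan--Tukia theorem. Dimensions and measures are computed with a Riemannian metric on $\Fc$.

\begin{theorem}[see Theorem \ref{thm:dimension}]\label{thm:dimension intro}
If $\Gamma\subset\Osf(p,q)$ is a non-elementary $\Psf_1$-transverse subgroup, then $\dim_H\Lambda^{\rm con}(\Gamma)\le p-1$. Moreover:
\begin{itemize}
\item If $\Lambda(\Gamma)$ is homeomorphic to $S^{p-1}$, then it is a Lipschitz submanifold of $\Fc$.
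\item Otherwise, $\mathcal H^{p-1}(\Lambda^{\rm con}(\Gamma))=0$. If in addition $\Gamma$ is $\Psf_1$-Anosov, then $\dim_H\Lambda(\Gamma)<p-1$.
\end{itemize}
\end{theorem}

So Anosov limit sets have codimension at least $q-1$ in $\Fc$. For instance, the case $p=q=3$ shows that the limit set of a $\Psf_2$-Anosov subgroup of $\mathsf{SL}(4,\Rb)$ has dimension at most $2$ in the four-dimensional Grassmannian of planes. The bound $p-1$ cannot be lowered by excluding convex cocompact groups, see Remark \ref{rem:examples}.

Both theorems come from a finer estimate, which involves the linear functional
$$
J:=h\kappa_1-d(\kappa_2+\dots+\kappa_q).
$$

\begin{theorem}[see Theorem \ref{thm:growth}]\label{thm:J intro}
If $\Gamma\subset\GG$ is a non-elementary $\Psf_1$-transverse subgroup, then $\#\{\gamma\in\Gamma:J(\gamma)\le T\}=O(e^T)$. If $\Lambda(\Gamma)$ is not homeomorphic to $S^{dp-1}$, then $\sum_{\gamma\in\Gamma}e^{-J(\gamma)}<+\infty$.
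\end{theorem}

As an application, we bound the bottom $\lambda_0$ of the $L^2$-spectrum of the Laplacian. The half sum of the positive roots is $\rho=\sum_i\rho_i\kappa_i$, where
$$
\rho_i=\tfrac d2(p-q)+d-1+d(q-i),
$$
and $\lambda_0(X)=\rho_1^2+\dots+\rho_q^2$. Taking the quotient by a transverse group removes at most the last term.

\begin{corollary}[see Corollary \ref{cor:spectrum}]
If $\Gamma\subset\GG$ is a torsion-free, non-elementary $\Psf_1$-transverse subgroup, then
$$
\lambda_0(\Gamma\backslash X)\ge\rho_1^2+\dots+\rho_{q-1}^2 .
$$
If $\rho_q>0$ and $\Gamma$ is relatively $\Psf_1$-Anosov, then equality holds if and only if $\Gamma$ is standard and acts on $\Hyp^p_\Kb$ as a lattice.
\end{corollary}

\subsection{The framework for the proofs}
Comparing volumes in $\Fc$ is too wasteful, so we work in the space $\Yc$ of maximal isotropic subspaces. We thicken a subset of $\Fc$ to the set of all $W\in\Yc$ which contain one of its points. By transversality, no $W$ contains two limit points. We prove a quantitative form of this fact: if the thickened shadows of two group elements meet, then $\kappa_1$ is coarsely additive on the pair. The thickened shadow of $\gamma$ has volume at least a constant times $e^{-J(\gamma)}$, and this gives the counting bound.

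The difference $h\kappa_1-J=d(\kappa_2+\dots+\kappa_q)$ is the source of rigidity. Comparing a Patterson--Sullivan measure of dimension $h$ with the volume on $\Yc$, we show that $\kappa_2$ stays bounded on the way to almost every limit point. Ergodicity transfers this bound to the eigenvalues of all group elements, and a theorem of Benoist then identifies the span of the limit set.

\subsection*{Historical remarks}
\begin{enumerate}
\item For $\Hyp^{p,q-1}$-convex cocompact groups, Glorieux and Monclair \cite{GM} bounded the pseudo-Riemannian critical exponent by $\dim_H\Lambda(\Gamma)\le p-1$. Rigidity for closed surface groups with $p=2$ is due to Bishop--Steger \cite{BS} and Glorieux--Monclair when $q=2$, and to Collier--Tholozan--Toulisse \cite{CTT} for all $q$. The proofs in \cite{CTT,MV} use invariant maximal spacelike submanifolds, which play no role here.

\item When $\Kb=\Rb$, the functional $J$ is an unstable Jacobian in the sense of Pozzetti, Sambarino and Wienhard \cite{PSW}. They proved that it has critical exponent one for strongly irreducible Anosov groups whose limit set is a Lipschitz $(p-1)$-sphere, and deduced that $\delta_X\le p-1$ for these groups. In Section \ref{sec:dimension} we use their method of covering a limit set by ellipsoids, which adapts Falconer's method for self-affine sets.

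\item Lee and Oh \cite{LO} showed that limit sets of Zariski dense Borel Anosov groups in higher rank are Lebesgue null. Ledrappier and Lessa \cite{LL} obtained a definite dimension gap in flag manifolds of $\mathsf{SL}(n,\Rb)$.

\item The domain of discontinuity in $\Yc$ which we use is due to Frances \cite{Fra} for $\Osf(p,2)$ and to Guichard--Wienhard \cite{GW} in general. It is an instance of the thickening construction of Kapovich--Leeb--Porti \cite{KLP2}.

\item The rigidity argument needs the Patterson--Sullivan measures and the ergodicity theorem of Canary--Zhang--Zimmer \cite{CZZ1}. The use of shadows and Vitali-type coverings to compare measures goes back to Sullivan \cite{Sul1}.
\end{enumerate}

\section{Background and notation}

Throughout, $p\ge q\ge2$ and $V:=\Kb^{p+q}$ is a right $\Kb$-vector space. Lines, subspaces and their dimensions are taken over $\Kb$. We equip $V$ with its Euclidean norm $|\cdot|$ and the form
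$$
\ip{u,v}=\sum_{i\le p}\bar u_iv_i-\sum_{i>p}\bar u_iv_i .
$$
If $x$ and $y$ are lines spanned by unit vectors $u$ and $v$, and $g\in\GG$, we write $|\ip{x,y}|:=|\ip{u,v}|$ and $\norm{gx}:=|gu|$. Notice that
\begin{equation}\label{eq:pairing}
|\ip{gx,gy}|\,\norm{gx}\,\norm{gy}=|\ip{x,y}|\le1.
\end{equation}

\subsection{The Cartan projection}
Let $\varepsilon_1,\dots,\varepsilon_{p+q}$ be the standard basis of $V$. For $1\le i\le q$ set $e_{\pm i}:=(\varepsilon_i\pm\varepsilon_{p+i})/\sqrt2$, and let $E_0$ be the span of $\varepsilon_{q+1},\dots,\varepsilon_p$. The vectors $e_{\pm i}$ are isotropic and $\ip{e_i,e_{-i}}=1$. For $\kappa$ in
$$
\mathfrak a^+:=\{\kappa\in\Rb^q:\kappa_1\ge\dots\ge\kappa_q\ge0\},
$$
let $a_\kappa\in\GG$ multiply $e_{\pm i}$ by $e^{\pm\kappa_i}$ and fix $E_0$ pointwise. Let $\Ksf\subset\GG$ be the subgroup preserving $|\cdot|$. Every $g\in\GG$ can be written as $g=ka_{\kappa(g)}l$ with $k,l\in\Ksf$ and a unique $\kappa(g)\in\mathfrak a^+$, and $\kappa(g^{-1})=\kappa(g)$. The metric on $X=\GG/\Ksf$ is normalized so that $g$ moves the basepoint by $|\kappa(g)|$.

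The functions $\kappa_1$ and $\omega:=\kappa_1+\dots+\kappa_q$ are subadditive on $\GG$, because $\kappa_1$ and $d\omega$ are logarithms of operator norms on real exterior powers of $V$. We write $J(g):=J(\kappa(g))$. Since $h\ge d(q-1)\ge1$,
\begin{equation}\label{eq:J}
J=(h+d)\kappa_1-d\omega\qquad\text{and}\qquad\kappa_1-\kappa_2\le J\le h\kappa_1\ \text{ on }\mathfrak a^+.
\end{equation}

If $\kappa_1(g)>\kappa_2(g)$, then the line $U(g):=ke_1\Kb\in\Fc$ depends only on $g$, and $U(g^{-1})=l^{-1}e_{-1}\Kb$. If a unit vector $v$ spans a line $x$, then $gv$ has a Euclidean orthogonal decomposition
\begin{equation}\label{eq:decomp}
gv=v'+v'',\qquad v'\in U(g),\quad |v'|=e^{\kappa_1(g)}|\ip{x,U(g^{-1})}|,\quad|v''|\le e^{\kappa_2(g)}.
\end{equation}
This has the following immediate consequences, valid whenever the lines $U(\cdot)$ which appear are defined.

\begin{observation}\label{obs:basic}\
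\begin{enumerate}
\item $0\le\norm{gx}-e^{\kappa_1(g)}|\ip{x,U(g^{-1})}|\le e^{\kappa_2(g)}$ for every line $x$.
\item $\kappa_1(gg')\ge\kappa_1(g)+\kappa_1(g')+\log|\ip{U(g^{-1}),U(g')}|$.
\item Suppose $(\kappa_1-\kappa_2)(g_n)\to\infty$, $U(g_n)\to x^+$ and $U(g_n^{-1})\to x^-$. If $x_n\to x$ are lines and $|\ip{x,x^-}|\ne0$, then $g_nx_n\to x^+$.
\end{enumerate}
\end{observation}

\subsection{Transverse groups}
The limit set $\Lambda(\Gamma)$ of a $\Psf_1$-divergent group consists of the limits of $U(\gamma_n)$ along sequences of distinct elements of $\Gamma$. It is compact, $\Gamma$-invariant and unchanged by passing to a finite index subgroup. We say that $\Gamma$ is \emph{non-elementary} if $\Lambda(\Gamma)$ is infinite. A subset of $\Fc$ is \emph{transverse} if no two distinct points in it are orthogonal.

By Observation \ref{obs:basic}(3), a non-elementary $\Psf_1$-transverse group acts on its limit set as a convergence group, and this action is minimal. A point $x\in\Lambda(\Gamma)$ is \emph{conical} if there are $\gamma_n\in\Gamma$ and $a\ne b$ such that $\gamma_n^{-1}x\to a$ and $\gamma_n^{-1}y\to b$ for all $y\in\Lambda(\Gamma)\setminus\{x\}$. A $\Psf_1$-transverse group is \emph{$\Psf_1$-Anosov} if it is word hyperbolic and $\Lambda(\Gamma)$ is equivariantly homeomorphic to $\partial\Gamma$, see \cite{KLP1}. In this case every limit point is conical. It is \emph{relatively $\Psf_1$-Anosov} if it is relatively hyperbolic and $\Lambda(\Gamma)$ is equivariantly homeomorphic to its Bowditch boundary. We regard Anosov groups as relatively Anosov.

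\subsection{Patterson--Sullivan measures}
Let $\GG^\circ$ be the identity component of $\GG$. In the adjoint group of $\GG^\circ$, our transverse groups are the $\Psf_\theta$-transverse groups of \cite{CZZ1}, where $\theta=\{\kappa_1-\kappa_2\}$. (For $\Osf(2,2)$, the set $\theta$ consists of both simple roots.) The functional $\kappa_1$ is a combination of the fundamental weights of $\theta$ and is invariant under the opposition involution. Its value on the Iwasawa cocycle is $\log\norm{gx}$. So we have the following special cases of known results.

\begin{theorem}[{Canary--Zhang--Zimmer \cite[Prop.\ 3.2 and Thm.\ 1.4]{CZZ1}}]\label{thm:PS}
Suppose $\Gamma\subset\GG^\circ$ is non-elementary and $\Psf_1$-transverse, $\delta:=\delta_1(\Gamma)<+\infty$ and $\sum_\gamma e^{-\delta\kappa_1(\gamma)}=+\infty$. Then there is a non-atomic probability measure $\mu$ on $\Lambda(\Gamma)$ such that
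$$
\mu(\gamma A)=\int_A\norm{\gamma x}^{-\delta}\,d\mu(x)
$$
for all $\gamma\in\Gamma$ and all Borel sets $A$. The action of $\Gamma$ on the space $\Lambda(\Gamma)^{(2)}$ of pairs of distinct limit points is ergodic with respect to $\mu\otimes\mu$.
\end{theorem}

\begin{theorem}[{Canary--Zhang--Zimmer \cite{CZZ2}; Sambarino \cite{Sam} for Anosov groups}]\label{thm:divergence}
If $\Gamma\subset\GG$ is non-elementary and relatively $\Psf_1$-Anosov and $\delta:=\delta_1(\Gamma)<+\infty$, then $\sum_\gamma e^{-\delta\kappa_1(\gamma)}=+\infty$.
\end{theorem}

\section{Shadows and their thickenings}

In this section, we establish the two estimates on which the paper rests. Let $\Yc$ be the space of $q$-dimensional totally isotropic subspaces of $V$. It is a compact manifold on which $\Ksf$ acts transitively, and we let $m$ be its $\Ksf$-invariant probability measure. The \emph{thickening} of $A\subset\Fc$ is
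$$
\Th(A):=\{W\in\Yc: x\subset W\text{ for some }x\in A\},
$$
which is compact if $A$ is. For $\epsilon>0$, the \emph{shadow} of $g\in\GG$ is
$$
\Oc_\epsilon(g):=\{x\in\Fc:\norm{g^{-1}x}\le\epsilon^{-1}e^{-\kappa_1(g)}\}=g\{y\in\Fc:\norm{gy}\ge\epsilon e^{\kappa_1(g)}\}.
$$

\begin{proposition}\label{prop:volume}
There exist $\epsilon_0,c_0>0$ such that $m(\Th(\Oc_\epsilon(g)))\ge c_0e^{-J(g)}$ for all $g\in\GG$ and $\epsilon\le\epsilon_0$.
\end{proposition}

\begin{proposition}\label{prop:additive}
Suppose $\Gamma\subset\GG$ is $\Psf_1$-transverse and $\epsilon>0$. There exists $C_\epsilon>0$ such that if $\gamma,\eta\in\Gamma$, $\kappa_1(\gamma)\le\kappa_1(\eta)$ and $\Th(\Oc_\epsilon(\gamma))\cap\Th(\Oc_\epsilon(\eta))\ne\emptyset$, then
$$
\kappa_1(\eta)\ge\kappa_1(\gamma)+\kappa_1(\gamma^{-1}\eta)-C_\epsilon.
$$
\end{proposition}

Coarse additivity is familiar when the shadows themselves meet in the limit set, compare \cite[Prop.\ 6.3]{CZZ1}. Here it is enough that they contain orthogonal lines.

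\begin{proof}[Proof of Proposition \ref{prop:additive}]
If the statement fails, then there are pairs $\gamma_n,\eta_n$ satisfying the hypotheses such that, with $g_n:=\gamma_n^{-1}\eta_n$,
$$
D_n:=\kappa_1(\gamma_n)+\kappa_1(g_n)-\kappa_1(\eta_n)\to\infty.
$$
Since $D_n\le2\kappa_1(\gamma_n)\le2\kappa_1(\eta_n)$ and $D_n\le\kappa_1(g_n)$, the sequences $\gamma_n$, $\eta_n$ and $g_n$ all leave every finite set. After passing to a subsequence,
$$
U(\gamma_n^{-1})\to a,\quad U(\eta_n^{-1})\to b,\quad U(g_n)\to a',\quad U(g_n^{-1})\to b',
$$
where all four limits lie in $\Lambda(\Gamma)$. Observation \ref{obs:basic}(2), applied to $\eta_n=\gamma_ng_n$, shows that $a$ and $a'$ are orthogonal. So $a=a'$. Since $\kappa_1(\eta_n)+\kappa_1(g_n^{-1})-\kappa_1(\gamma_n)\ge D_n$, the same argument applied to $\gamma_n=\eta_ng_n^{-1}$ gives $b=b'$.

Choose $x_n\in\Oc_\epsilon(\gamma_n)$ and $x_n'\in\Oc_\epsilon(\eta_n)$ which lie in a common element of $\Yc$, and so are orthogonal. We may assume that $\gamma_n^{-1}x_n\to y$ and $\eta_n^{-1}x'_n\to y'$. By Observation \ref{obs:basic}(1), $|\ip{y,a}|\ge\epsilon$ and $|\ip{y',b}|\ge\epsilon$. The second inequality and Observation \ref{obs:basic}(3) imply that
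$$
\gamma_n^{-1}x_n'=g_n(\eta_n^{-1}x_n')\to a.
$$
But $\gamma_n^{-1}x_n'$ is orthogonal to $\gamma_n^{-1}x_n$, so $a$ is orthogonal to $y$. This contradicts the first inequality.
\end{proof}

To estimate volumes we use a chart of $\Yc$ in which $a_\kappa$ is linear. Set
$$
(f_1,\dots,f_q):=(e_1,e_{-2},\dots,e_{-q})\quad\text{and}\quad(f_1^*,\dots,f_q^*):=(e_{-1},e_2,\dots,e_q).
$$
Consider the open set of $W\in\Yc$ which are graphs over the span of the $f_i$. Such a subspace has a unique basis of the form
\begin{equation}\label{eq:chart}
w_i=f_i+b_i+\sum_{j=1}^qf_j^*\Big(s_{ji}-\tfrac12\ip{b_j,b_i}\Big),\qquad b_i\in E_0,\quad s_{ji}\in\Kb.
\end{equation}
Since $\ip{w_i,w_k}=s_{ik}+\bar s_{ki}$, the only constraint is that the matrix $(s_{ij})$ be skew-Hermitian. We split the resulting coordinates into
$$
\xi:=(b_1,s_{11},s_{12},\dots,s_{1q})\quad\text{and}\quad\zeta:=(b_j,s_{jk})_{2\le j\le k\le q}.
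$$
The element $a_\kappa$ preserves the chart. It multiplies
\begin{itemize}
\item $b_1$, which has real dimension $d(p-q)$, by $e^{-\kappa_1}$,
\item $s_{11}$, which has real dimension $d-1$, by $e^{-2\kappa_1}$,
\item each $s_{1j}$ with $j\ge2$, which has real dimension $d$, by $e^{\kappa_j-\kappa_1}$, and
\item $b_j$ and $s_{jk}$, for $j,k\ge2$, by $e^{\kappa_j}$ and $e^{\kappa_j+\kappa_k}$.
\end{itemize}
Thus $\xi$ ranges over $\Rb^{dp-1}$, and $a_\kappa$ acts on it diagonally with entries at most one and determinant $e^{-J(\kappa)}$. It acts on $\zeta$ diagonally with entries at least one.

\begin{lemma}\label{lem:box}
If $B\subset\Yc$ is a neighborhood of a point of the chart with $\zeta=0$, then there exists $c>0$ such that $m(a_\kappa B)\ge ce^{-J(\kappa)}$ for all $\kappa\in\mathfrak a^+$.
\end{lemma}

\begin{proof}
The set $B$ contains a product $B_1\times B_2$ of Euclidean balls, where $B_2$ is centered at $\zeta=0$. Then $a_\kappa B\supset(a_\kappa B_1)\times B_2$. The latter set lies in a compact subset of the chart which does not depend on $\kappa$, and its Lebesgue measure is $e^{-J(\kappa)}$ times that of $B_1\times B_2$. The lemma follows because $m$ has a smooth positive density.
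\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:volume}]
Let $B$ be a compact neighborhood of the origin of the chart, and choose $\epsilon_0$ so that $|w_1|\le\epsilon_0^{-1}$ on $B$. Write $g=ka_\kappa l$. If $W\in B$, then $|a_\kappa w_1|\ge e^{\kappa_1}\ge\epsilon_0e^{\kappa_1}|w_1|$. So $ka_\kappa w_1=g(l^{-1}w_1)$ spans a line in $\Oc_{\epsilon_0}(g)$. Hence $ka_\kappa B\subset\Th(\Oc_\epsilon(g))$ for all $\epsilon\le\epsilon_0$, and Lemma \ref{lem:box} applies.
\end{proof}

\section{The growth bound}

We now prove Theorem \ref{thm:J intro} and the first half of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:growth}
Suppose $\Gamma\subset\GG$ is a non-elementary $\Psf_1$-transverse subgroup.
\begin{enumerate}
\item There exists $C>0$ such that, for all $T\ge0$,
$$
\#\{\gamma\in\Gamma:J(\gamma)\le T\}\le Ce^T\quad\text{and}\quad\#\{\gamma\in\Gamma:\kappa_1(\gamma)\le T\}\le Ce^{hT}.
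$$
\item If $\Lambda(\Gamma)$ is not homeomorphic to $S^{dp-1}$, then $\sum_{\gamma\in\Gamma}e^{-J(\gamma)}<+\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of part (1)]
Let $\Ac_n:=\{\gamma\in\Gamma:n\le J(\gamma)<n+1\}$ and $\epsilon:=\epsilon_0$. Suppose that $\gamma,\eta\in\Ac_n$ have intersecting thickened shadows, and label them so that $\kappa_1(\gamma)\le\kappa_1(\eta)$. Proposition \ref{prop:additive}, Equation \eqref{eq:J} and the subadditivity of $\omega$ give
$$
J(\eta)\ge J(\gamma)+J(\gamma^{-1}\eta)-(h+d)C_\epsilon.
$$
So $\gamma^{-1}\eta$ and its inverse lie in $F:=\{g\in\Gamma:J(g)\le1+(h+d)C_\epsilon\}$, which is finite by \eqref{eq:J}. Therefore each point of $\Yc$ lies in at most $\#F$ of the sets $\Th(\Oc_\epsilon(\gamma))$ with $\gamma\in\Ac_n$. By Proposition \ref{prop:volume},
$$
c_0e^{-(n+1)}\#\Ac_n\le\#F.
$$
Summing over $0\le n\le T$ proves the first bound. The second follows since $J\le h\kappa_1$.
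\end{proof}

For part (2) we need a family of projections of the limit set. Given $x\in\Fc$ and $Z\in\Yc$ containing $x$, let
$$
\Tc(x,Z):=\{W\in\Yc:x\not\subset W\text{ and }\dim(W\cap Z)=q-1\}.
$$
Set $x_0:=e_{-1}\Kb$ and let $Z_0$ be the span of $e_{-1},\dots,e_{-q}$. The next lemma, like the chart \eqref{eq:chart}, is valid for all $p\ge q\ge1$.

\begin{lemma}\label{lem:projection}\
\begin{enumerate}
\item $\Tc(x_0,Z_0)$ is the subset $\{\zeta=0\}$ of the chart. In particular, every $\Tc(x,Z)$ is homeomorphic to $\Rb^{dp-1}$.
\item If $L\subset\Fc$ is compact and transverse, $x\in L$ and $x\subset Z\in\Yc$, then $L\setminus\{x\}$ is homeomorphic to $\Tc(x,Z)\cap\Th(L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\zeta=0$, then $w_j=e_{-j}+e_{-1}s_{1j}\in Z_0$ for $j\ge2$, while $\ip{e_{-1},w_1}=1$. So $W\in\Tc(x_0,Z_0)$. Conversely, if $W\in\Tc(x_0,Z_0)$, then $W\cap Z_0$ is a hyperplane in $Z_0$ which does not contain $x_0$. So it has a basis $w_j=e_{-j}+e_{-1}c_j$, $j\ge2$. An isotropic line which is orthogonal to a maximal isotropic subspace is contained in it. Hence $W$ contains a vector $w_1$ with $\ip{e_{-1},w_1}=1$. After subtracting a combination of $w_2,\dots,w_q$ from $w_1$, we obtain a basis of the form \eqref{eq:chart} with $\zeta=0$. The last assertion holds because $\GG$ acts transitively on pairs $(x,Z)$, by Witt's theorem.

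(2) If $y\in L\setminus\{x\}$, then $y$ is not orthogonal to $x$, so
$$
\pi(y):=y\oplus(Z\cap y^\perp)
$$
lies in $\Tc(x,Z)$ and depends continuously on $y$. The map $\pi$ is injective, since an isotropic subspace contains at most one point of $L$. It is proper, since if $y_n\to x$, then every accumulation point of $\pi(y_n)$ contains $x$. Finally, if $W\in\Tc(x,Z)$ contains $y\in L$, then $y\ne x$ and $W\cap Z\subset Z\cap y^\perp$. Comparing dimensions gives $W=\pi(y)$.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:growth}]
Let $\Omega:=\Yc\setminus\Th(\Lambda(\Gamma))$, an open $\Gamma$-invariant set. We first recall why $\Gamma$ acts properly on $\Omega$. Otherwise there are distinct $\gamma_n\in\Gamma$ and $W_n\to W\in\Omega$ such that $\gamma_nW_n\to W'\in\Omega$. We may assume that $U(\gamma_n^{\pm1})\to x^\pm\in\Lambda(\Gamma)$. Since $x^-\not\subset W$, some line in $W$ is not orthogonal to $x^-$. Approximating it by lines in $W_n$ and applying Observation \ref{obs:basic}(3), we find that $x^+\subset W'$. This is impossible.

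It therefore suffices to find a compact set $D\subset\Omega$ and $c>0$ such that
\begin{equation}\label{eq:hole}
m(\gamma D)\ge ce^{-J(\gamma)}\quad\text{for all but finitely many }\gamma\in\Gamma,
\end{equation}
because the sets $\gamma D$ overlap with bounded multiplicity.

Consider the compact set $\mathcal L:=\{l\in\Ksf:l^{-1}x_0\in\Lambda(\Gamma)\}$, and fix $l\in\mathcal L$. We claim that $l\Omega$ meets $\Tc(x_0,Z_0)$. If not, Lemma \ref{lem:projection} shows that the complement of $x_0$ in the compact set $l\Lambda(\Gamma)$ is homeomorphic to $\Rb^{dp-1}$. Then $\Lambda(\Gamma)$ is homeomorphic to $S^{dp-1}$, contrary to our assumption.

So there is a compact neighborhood $B_l$ of a point with $\zeta=0$ such that $l^{-1}B_l\subset\Omega$. Choose a compact neighborhood $N_l$ of $l$ in $\Ksf$ such that $N_l^{-1}B_l\subset\Omega$. The interiors of finitely many of these neighborhoods, say $N_1,\dots,N_r$, cover $\mathcal L$. Let $B_1,\dots,B_r$ be the corresponding subsets of $\Yc$, and set $D:=\bigcup_iN_i^{-1}B_i$.

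Write each $\gamma\in\Gamma$ as $k_\gamma a_{\kappa(\gamma)}l_\gamma$. Along a sequence of distinct elements, $l_\gamma^{-1}x_0=U(\gamma^{-1})$ accumulates only on $\Lambda(\Gamma)$. So, with finitely many exceptions, $l_\gamma$ lies in some $N_i$. Then $\gamma D\supset k_\gamma a_{\kappa(\gamma)}B_i$, and \eqref{eq:hole} follows from Lemma \ref{lem:box}.
\end{proof}

\section{Hausdorff dimension of limit sets}\label{sec:dimension}

In this section, $\Kb=\Rb$, so $h=p-1$. We convert Theorem \ref{thm:growth} into a statement about limit sets.

\begin{theorem}\label{thm:dimension}
Suppose $\Gamma\subset\Osf(p,q)$ is a non-elementary $\Psf_1$-transverse subgroup.
\begin{enumerate}
\item $\dim_H\Lambda^{\rm con}(\Gamma)\le p-1$.
\item If $\Lambda(\Gamma)$ is not homeomorphic to $S^{p-1}$, then $\mathcal H^{p-1}(\Lambda^{\rm con}(\Gamma))=0$. If in addition $\Gamma$ is $\Psf_1$-Anosov, then $\dim_H\Lambda(\Gamma)<p-1$.
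\item If $\Lambda(\Gamma)$ is homeomorphic to $S^{p-1}$, then it is a Lipschitz submanifold of $\Fc$.
\end{enumerate}
\end{theorem}

Identify $\{e_1,e_{-1}\}^\perp$ with $\Rb^{p-1,q-1}$. The \emph{Minkowski chart} sends $u\in\Rb^{p-1,q-1}$ to the line spanned by
$$
\hat u:=e_1+u-\tfrac12\ip{u,u}e_{-1}.
$$
Its image is the set of points of $\Fc$ which are not orthogonal to $x_0$.

\begin{lemma}\label{lem:cover}
If $s>0$ and
$$
\Phi(s):=\sum_{\gamma\in\Gamma}e^{-s\kappa_1(\gamma)+\kappa_2(\gamma)+\dots+\kappa_q(\gamma)}<+\infty,
$$
then $\mathcal H^s(\Lambda^{\rm con}(\Gamma))=0$.
\end{lemma}

\begin{proof}
Let $x$ be conical, with $\gamma_n$, $a$ and $b$ as in the definition. The sequence $\gamma_n$ leaves every finite set, and Observation \ref{obs:basic}(3) forces $U(\gamma_n^{-1})\to b$. By Observation \ref{obs:basic}(1), $x\in\Oc_\epsilon(\gamma_n)$ for any $\epsilon<|\ip{a,b}|$ and all large $n$. So it suffices to fix $\epsilon$ and show that the set of points which lie in $\Oc_\epsilon(\gamma)$ for infinitely many $\gamma$ is $\mathcal H^s$-null.

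Write $\gamma=ka_\kappa l$, and discard the finitely many $\gamma$ with $e^{\kappa_2-\kappa_1}>\epsilon/2$. By Observation \ref{obs:basic}(1),
$$
\Oc_\epsilon(\gamma)\subset ka_\kappa\{y\in\Fc:|\ip{y,x_0}|\ge\epsilon/2\}.
$$
The set in braces lies in a fixed cube about the origin of the Minkowski chart. There $a_\kappa$ acts diagonally, with entries $e^{\kappa_j-\kappa_1}$ for $2\le j\le q$, the entry $e^{-\kappa_1}$ repeated $p-q$ times, and entries $e^{-\kappa_j-\kappa_1}$ for $2\le j\le q$. In particular, it maps the cube into itself. Hence $\Oc_\epsilon(\gamma)$ is covered by at most $Ce^{\kappa_2+\dots+\kappa_q}$ sets of diameter at most $Ce^{-\kappa_1}$, where $C$ depends only on $\epsilon$. The sum of the $s$-th powers of these diameters, over all $\gamma$ outside a finite set, is bounded by a constant times a tail of $\Phi(s)$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
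(1) If $s>h$, then \eqref{eq:J} gives
$$
s\kappa_1-(\kappa_2+\dots+\kappa_q)=J+(s-h)\kappa_1\ge\tfrac shJ.
$$
So $\Phi(s)<+\infty$ by Theorem \ref{thm:growth}(1), and Lemma \ref{lem:cover} applies.

(2) Theorem \ref{thm:growth}(2) says that $\Phi(p-1)<+\infty$, which gives the first assertion. Now suppose that $\Gamma$ is Anosov, and let $|\cdot|_S$ be a word length. There exists $C_0$ such that
\begin{equation}\label{eq:geodesic}
\kappa_1(\gamma\eta)\ge\kappa_1(\gamma)+\kappa_1(\eta)-C_0\quad\text{whenever }|\gamma\eta|_S=|\gamma|_S+|\eta|_S.
\end{equation}
Indeed, along a sequence of such pairs with defect tending to infinity, both lengths tend to infinity. So a subsequence of $(\gamma_n^{-1},\eta_n)$ converges to a pair of distinct points of $\partial\Gamma$. By Observation \ref{obs:basic}(3), $U(\gamma_n^{-1})$ and $U(\eta_n)$ converge to the corresponding points of $\Lambda(\Gamma)$. These are not orthogonal, which contradicts Observation \ref{obs:basic}(2).

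Let $\Phi_n(s)$ be the part of $\Phi(s)$ coming from elements of word length $n$. The summand is $e^{-(s+1)\kappa_1+\omega}$, so \eqref{eq:geodesic} and the subadditivity of $\omega$ give
$$
\Phi_{n+n'}(s)\le e^{pC_0}\Phi_n(s)\Phi_{n'}(s)\quad\text{for all }0<s\le p-1.
$$
Since $\Phi(p-1)<+\infty$, we have $e^{pC_0}\Phi_n(p-1)<1$ for some $n\ge1$. The finite sum $\Phi_n$ is continuous, so $e^{pC_0}\Phi_n(s)<1$ for some $s\in(0,p-1)$. Then $\Phi_k(s)$ decays exponentially in $k$, and $\Phi(s)<+\infty$. As every limit point is conical, $\dim_H\Lambda(\Gamma)\le s$.

(3) Fix $x\in\Lambda(\Gamma)$. After conjugating, we may assume that $x=x_0$. Then $\Lambda(\Gamma)\setminus\{x\}$ is a closed subset $M$ of the Minkowski chart which is homeomorphic to $\Rb^{p-1}$. Since
$$
\ip{\hat u,\hat v}=-\tfrac12\ip{u-v,u-v},
$$
the quantity $\ip{u-v,u-v}$ is non-zero for distinct $u,v\in M$. The space of unordered pairs of distinct points of $\Rb^{p-1}$ is connected, so its sign is constant.

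If the sign is positive, then $M$ is the graph of a $1$-Lipschitz map from a closed subset of $\Rb^{p-1}$ to $\Rb^{q-1}$. By invariance of domain this subset is also open, so it is all of $\Rb^{p-1}$. If the sign is negative, then $M$ injects continuously into $\Rb^{q-1}$. So $p=q$, and the same argument applies with the factors exchanged. Since $x$ was arbitrary, $\Lambda(\Gamma)$ is a Lipschitz submanifold.
\end{proof}

\begin{remark}\label{rem:examples}
The bound $p-1$ is approached by Anosov groups which are not convex cocompact for either sign of the form. Take a closed hyperbolic $p$-manifold with a non-separating two-sided totally geodesic hypersurface \cite{Mil}, and cut the associated $n$-fold cyclic cover along one lift of the hypersurface. This gives convex cocompact groups $\Gamma_n\subset\Osf(p,1)$ with $\Lambda(\Gamma_n)\ne S^{p-1}$. Their convex cores have volume tending to infinity and fixed boundary, so $\lambda_0(\Gamma_n\backslash\Hyp^p_\Rb)\to0$. Hence $\delta_1(\Gamma_n)=\dim_H\Lambda(\Gamma_n)\to p-1$, by \cite{Sul1,Sul3}.

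Choose a closed round ball in $S^{p-1}\setminus\Lambda(\Gamma_n)$, bounded by $u^\perp$ where $u\in\Rb^{p,1}$ and $\ip{u,u}=1$. Let $z$ be an interior point of the ball. Let $y$ be the line spanned by $u+u'$, where $u'$ is orthogonal to $\Rb^{p,1}$ and $\ip{u',u'}=-1$. Then $\Lambda(\Gamma_n)\cup\{y,z\}$ is transverse. Let $g\in\Osf(p,q)$ be proximal with attracting point $y$ and repelling point $z$. By the combination theorem of Dey--Kapovich--Leeb \cite{DKL}, a finite index subgroup of $\Gamma_n$ and a power of $g$ generate a $\Psf_1$-Anosov group. For distinct $x,x'\in\Lambda(\Gamma_n)$, the triple $x,x',z$ has signature $(2,1)$, while $x,y,z$ has signature $(1,2)$.
\end{remark}

\section{Rigidity in the divergent case}

In this section, we return to general $\Kb$ and complete the proof of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:rigidity}
Suppose $\Gamma\subset\GG$ is a non-elementary $\Psf_1$-transverse subgroup and $\sum_{\gamma\in\Gamma}e^{-h\kappa_1(\gamma)}=+\infty$. Then the span of $\Lambda(\Gamma)$ is non-degenerate of signature $(p,1)$ or $(1,p)$, and $\Lambda(\Gamma)$ consists of all the isotropic lines in it. In particular, $\Gamma$ is standard.
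\end{theorem}

Fix such a group and write $\Lambda:=\Lambda(\Gamma)$. Passing to a finite index subgroup, we may assume that $\Gamma\subset\GG^\circ$. Since $J\le h\kappa_1$, Theorem \ref{thm:growth} shows that $\delta_1(\Gamma)=h$ and that $\Lambda$ is homeomorphic to $S^{dp-1}$. Let $\mu$ be the measure given by Theorem \ref{thm:PS}. Its transformation rule and the second description of shadows imply that
\begin{equation}\label{eq:shadow}
\mu(\Oc_\epsilon(\gamma))\le\epsilon^{-h}e^{-h\kappa_1(\gamma)}.
\end{equation}

\subsection{Bounding the second singular value}
The main step is the following maximal inequality.

\begin{lemma}\label{lem:maximal}
For every $\epsilon\in(0,\epsilon_0]$ there exists $C>0$ such that, for all $R\ge0$,
$$
\mu\Big(\bigcup_{\gamma\in\Gamma,\ \kappa_2(\gamma)\ge R}\Oc_\epsilon(\gamma)\Big)\le Ce^{-dR}.
$$
\end{lemma}

\begin{proof}
List the elements with $\kappa_2\ge R$ in order of non-decreasing $\kappa_1$. Going through the list, select $\gamma$ if $\Th(\Oc_\epsilon(\gamma))$ is disjoint from the thickened shadows of all previously selected elements. Let $\Ac$ be the set of selected elements. By Proposition \ref{prop:volume},
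$$
\sum_{\gamma\in\Ac}e^{-h\kappa_1(\gamma)}\le e^{-dR}\sum_{\gamma\in\Ac}e^{-J(\gamma)}\le c_0^{-1}e^{-dR}.
$$
If $\eta$ is on the list, then its thickened shadow meets that of some $\gamma\in\Ac$ with $\kappa_1(\gamma)\le\kappa_1(\eta)$. For $x\in\Oc_\epsilon(\eta)$, Proposition \ref{prop:additive} gives
$$
\norm{\gamma^{-1}x}\le e^{\kappa_1(\gamma^{-1}\eta)}\norm{\eta^{-1}x}\le\epsilon^{-1}e^{\kappa_1(\gamma^{-1}\eta)-\kappa_1(\eta)}\le\epsilon^{-1}e^{C_\epsilon}e^{-\kappa_1(\gamma)}.
$$
So $\Oc_\epsilon(\eta)\subset\Oc_{\epsilon'}(\gamma)$, where $\epsilon':=\epsilon e^{-C_\epsilon}$. Applying \eqref{eq:shadow} to the sets $\Oc_{\epsilon'}(\gamma)$ with $\gamma\in\Ac$ completes the proof.
\end{proof}

Letting $R\to\infty$, we see that $\mu$-almost every $x$ satisfies
\begin{equation}\label{eq:good}
\sup\{\kappa_2(\gamma):\gamma\in\Gamma,\ x\in\Oc_\epsilon(\gamma)\}<+\infty\quad\text{for every }\epsilon>0.
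\end{equation}
By minimality $\mu$ has full support in $\Lambda$, so by ergodicity almost every pair has a dense orbit in $\Lambda^{(2)}$. Fix a pair $(x,y)\in\Lambda^{(2)}$ with a dense orbit such that both $x$ and $y$ satisfy \eqref{eq:good}. Let $E:=(x\oplus y)^\perp$, and for $t>0$ let
$$
\Gamma_t:=\{\gamma\in\Gamma:|\ip{\gamma^{-1}x,\gamma^{-1}y}|\ge t\}.
$$

\begin{lemma}\label{lem:middle}
For every $t>0$ there exists $M_t$ such that $M_t^{-1}|w|\le|\gamma^{-1}w|\le M_t|w|$ for all $w\in E$ and $\gamma\in\Gamma_t$.
\end{lemma}

\begin{proof}
We may ignore finitely many $\gamma$. The function $z\mapsto\max\{|\ip{x,z}|,|\ip{y,z}|\}$ is continuous and positive on $\Lambda$. So we may assume that its value at $U(\gamma)$ is at least some fixed $c>0$, and also that $e^{\kappa_2(\gamma)-\kappa_1(\gamma)}\le ct/2$.

By symmetry, suppose that $|\ip{y,U(\gamma)}|\ge c$. Then $\norm{\gamma^{-1}y}\ge ce^{\kappa_1(\gamma)}$, and \eqref{eq:pairing} implies that $x\in\Oc_{ct}(\gamma)$. By \eqref{eq:good}, $\kappa_2(\gamma)\le R$ for a constant $R$ which does not depend on $\gamma$. By Observation \ref{obs:basic}(1),
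$$
|\ip{\gamma^{-1}x,U(\gamma^{-1})}|\ge ct/2.
$$
Let $w\in E$ be a unit vector. As in \eqref{eq:decomp}, write $\gamma^{-1}w=w'+w''$ with $w'\in U(\gamma^{-1})$ and $|w''|\le e^R$. Since $\gamma^{-1}w$ is orthogonal to $\gamma^{-1}x$ for the form $\ip{\cdot,\cdot}$, we have $(ct/2)|w'|\le|w''|$. This proves the upper bound.

The form is non-degenerate on $E$. So there is $c'>0$ such that for each unit vector $w\in E$ there is a unit vector $v\in E$ with
$$
c'\le|\ip{w,v}|\le|\gamma^{-1}w|\,|\gamma^{-1}v|.
$$
The upper bound for $v$ now gives the lower bound for $w$.
\end{proof}

\begin{lemma}\label{lem:eigenvalues}
Every $g\in\Gamma$, viewed as a real linear map, has at most $2d$ eigenvalues of modulus different from one, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $V^{>}$ and $V^{<}$ be the sums of the generalized eigenspaces of $g$ for the eigenvalues of modulus greater than one and less than one. Since $|\det_\Rb g|=1$, we may assume that both are non-zero. Then $g$ has infinite order, and along a subsequence $U(g^n)\to a$ and $U(g^{-n})\to b$, with $a,b\in\Lambda$. For a generic line $z$, both $g^nz$ and $g^ngz$ converge to $a$ along this subsequence. So $ga=a$ and $a\subset V^>$. Similarly, $gb=b$ and $b\subset V^<$. In particular, $a\ne b$.

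Let $t:=|\ip{a,b}|/2>0$, and choose $\gamma_n\in\Gamma$ such that $\gamma_n^{-1}(x,y)\to(a,b)$. Fix $k\in\mathbb Z$. Then also $g^k\gamma_n^{-1}(x,y)\to(a,b)$, so $\gamma_n$ and $\gamma_ng^{-k}$ lie in $\Gamma_t$ for large $n$. By Lemma \ref{lem:middle}, $|g^kw|\le M_t^2|w|$ for all $w\in\gamma_n^{-1}E$. Letting $n\to\infty$, we obtain the same inequality on $(a\oplus b)^\perp$. Since $M_t$ does not depend on $k$, the eigenvalues of $g$ on this invariant subspace have modulus one. Its real codimension is $2d$.
\end{proof}

\subsection{The span of the limit set}
Let $V_0\subset V$ be the span of $\Lambda$.

\begin{lemma}\label{lem:span}
The subspace $V_0$ is non-degenerate and contains a definite subspace of dimension $p$, and $V_0^\perp$ is definite. Every finite index subgroup of $\Gamma$ acts irreducibly on $V_0$.
\end{lemma}

\begin{proof}
Let $(p',q')$ be the signature of $V_0/(V_0\cap V_0^\perp)$. By transversality, $\Lambda$ maps injectively onto a compact transverse set of isotropic lines in this quotient. Applying Lemma \ref{lem:projection} there, after changing the sign of the form if necessary, we obtain a continuous injection of $\Rb^{dp-1}$ into $\Rb^{d\max\{p',q'\}-1}$. So $\max\{p',q'\}\ge p$, and $V_0$ contains a definite subspace of dimension $p$. As $p\ge q$, the orthogonal complement of this subspace is definite. It contains $V_0^\perp$, so $V_0^\perp$ is definite and $V_0\cap V_0^\perp=0$.

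Suppose $V'\subset V_0$ is non-zero and invariant under a finite index subgroup $\Gamma'$. By non-degeneracy, there are a line $z\subset V'$ and a point $x^-\in\Lambda$ which are not orthogonal. Choose distinct $\gamma_n\in\Gamma'$ such that $U(\gamma_n^{-1})\to x^-$ and $U(\gamma_n)$ converges, say to $x^+$. Then $\gamma_nz\to x^+$, so $x^+\subset V'$. Since $\Gamma'$ acts minimally on $\Lambda$, we conclude that $V'=V_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Let $\mathsf H$ be the Zariski identity component of the real Zariski closure of $\Gamma|_{V_0}$, and let $\mathfrak h$ be its Lie algebra. By Lemma \ref{lem:span}, $\mathsf H$ is non-compact and acts irreducibly on $V_0$. The vectors fixed by its unipotent radical form a non-zero invariant subspace, so $\mathsf H$ is reductive. A central element of $\mathfrak h$ with real eigenvalues is a real scalar by irreducibility, and hence vanishes because $\mathsf H$ preserves the form. So the center of $\mathsf H$ is compact.

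By Mostow \cite{Mos}, $\mathsf H$ is invariant under a Cartan involution of the isometry group of $V_0$. Thus there is an orthogonal decomposition $V_0=V_+\oplus V_-$ into a positive and a negative subspace, and a Cartan decomposition $\mathfrak h=\mathfrak k'\oplus\mathfrak p'$, such that $\mathfrak k'$ preserves $V_+$ and $V_-$ while $\mathfrak p'\ne0$ maps each into the other. For $Y\in\mathfrak p'$, the maps $Y|_{V_-}$ and $Y|_{V_+}$ are adjoint to one another up to sign.

Let $\mathfrak a'\subset\mathfrak p'$ be a Cartan subspace. Benoist \cite{Ben} proved that the closed cone generated by the Jordan projections of a Zariski dense subgroup of a semisimple group has non-empty interior. This applies to the subgroup $\Gamma|_{V_0}\cap\mathsf H$ of $\mathsf H$, since the center of $\mathsf H$ is compact. If $Y\in\mathfrak a'$ is the Jordan projection of $\gamma$, then the eigenvalues of $e^Y$ are the moduli of those of $\gamma|_{V_0}$. So Lemma \ref{lem:eigenvalues} shows that $Y$ has rank at most $2d$ as a real linear map. This condition is algebraic and invariant under scaling. It therefore holds on all of $\mathfrak a'$, and hence on $\mathfrak p'$, each element of which is conjugate into $\mathfrak a'$. We conclude that for every $Y\in\mathfrak p'$ the $\Kb$-linear map $Y|_{V_-}$ has rank at most one.

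If two maps of rank one have different kernels and different images, then their sum has rank two. So any two of the non-zero maps $Y|_{V_-}$ share a kernel or an image. It follows that they all have the same image or all have the same kernel. Indeed, if two of them have different kernels, then they have the same image, and the kernel of any third differs from one of their kernels.

In the first case, $L:=\mathfrak p'V_-$ is a line in $V_+$. It is invariant under $\mathfrak k'$, so $L\oplus V_-$ is invariant under $\mathfrak h$, and $V_+=L$ by irreducibility. In the second case, the adjoint maps $Y|_{V_+}$ have a common image, and the same argument shows that $V_-$ is a line. By Lemma \ref{lem:span}, $V_0$ has signature $(1,p)$ or $(p,1)$. Its isotropic lines form a sphere of dimension $dp-1$, which equals $\Lambda$ by invariance of domain.
\end{proof}

\section{Consequences of rigidity}

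We end by deducing the two corollaries stated in the introduction.

\begin{corollary}\label{cor:equality}
If $\Gamma\subset\GG$ is non-elementary and relatively $\Psf_1$-Anosov, then $\delta_X(\Gamma)\le\delta_1(\Gamma)\le h$ and the following are equivalent:
\begin{enumerate}
\item $\delta_X(\Gamma)=h$,
\item $\delta_1(\Gamma)=h$,
\item $\Gamma$ is standard and acts on $\Hyp^p_\Kb$ as a lattice.
\end{enumerate}
\end{corollary}

\begin{proof}
The inequalities follow from Theorem \ref{thm:growth}, and they show that (1) implies (2). If (2) holds, then Theorems \ref{thm:divergence} and \ref{thm:rigidity} imply that $\Gamma$ is standard with limit set $\partial\Hyp^p_\Kb$. Since this is its Bowditch boundary, every point of it is conical or bounded parabolic. So $\Gamma$ is geometrically finite with full limit set, and hence has finite covolume, see \cite{Bow}.

If $\Gamma$ is standard, then $\kappa(\gamma)$ is within a bounded distance of $(\operatorname{dist}(o,\gamma o),0,\dots,0)$, where $o\in\Hyp^p_\Kb$ and the metric has maximal sectional curvature $-1$. This metric has volume entropy $h$, which is the critical exponent of every lattice. So (3) implies (1).
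\end{proof}

\begin{corollary}\label{cor:spectrum}
If $\Gamma\subset\GG$ is a torsion-free, non-elementary $\Psf_1$-transverse subgroup, then $\lambda_0(\Gamma\backslash X)\ge\rho_1^2+\dots+\rho_{q-1}^2$. If $\rho_q>0$ and $\Gamma$ is relatively $\Psf_1$-Anosov, then equality holds if and only if $\Gamma$ is standard and acts on $\Hyp^p_\Kb$ as a lattice.
\end{corollary}

\begin{proof}
Finite covers do not change $\lambda_0$, so we may use the formula of Anker and Zhang \cite[Thm.\ 1.4]{AZ}. It states that $\lambda_0(\Gamma\backslash X)=\rho_1^2+\dots+\rho_q^2-\tau^2$, where
$$
\tau:=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-\rho(\kappa(\gamma))-s|\kappa(\gamma)|}<+\infty\Big\}.
$$
Since $\rho(\kappa)+s|\kappa|\ge(\rho_1+s)\kappa_1$ and $h=\rho_1+\rho_q$, Theorem \ref{thm:growth} gives
$$
\tau\le\max\{0,\delta_1(\Gamma)-\rho_1\}\le\rho_q.
$$
This proves the inequality. If $\tau=\rho_q>0$, then $\delta_1(\Gamma)=h$ and Corollary \ref{cor:equality} applies. Conversely, if $\Gamma$ is standard and acts as a lattice, then $\kappa_2,\dots,\kappa_q$ are bounded on $\Gamma$, so $\tau=h-\rho_1=\rho_q$.
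\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} J.-P. Anker and H.-W. Zhang, \emph{Bottom of the $L^2$ spectrum of the Laplacian on locally symmetric spaces}, Geom. Dedicata 216 (2022); arXiv:2006.06473.

\bibitem{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem{BS} C. Bishop and T. Steger, \emph{Representation theoretic rigidity in $\mathrm{PSL}(2,\mathbb R)$}, Acta Math. 170 (1993).

\bibitem{Bow} B. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. 77 (1995).

\bibitem{CZZ1} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson--Sullivan measures for transverse subgroups}, J. Mod. Dyn. 20 (2024).

\bibitem{CZZ2} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson--Sullivan measures for relatively Anosov groups}, Math. Ann. (2025).

\bibitem{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$}, Duke Math. J. 168 (2019).

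\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018).

\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.

\bibitem{DKL} S. Dey, M. Kapovich and B. Leeb, \emph{A combination theorem for Anosov subgroups}, Math. Z. 293 (2019).

\bibitem{Fra} C. Frances, \emph{Lorentzian Kleinian groups}, Comment. Math. Helv. 80 (2005).

\bibitem{GM} O. Glorieux and D. Monclair, \emph{Critical exponent and Hausdorff dimension in pseudo-Riemannian hyperbolic geometry}, Int. Math. Res. Not. (2021); arXiv:1606.05512.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{KLP1} M. Kapovich, B. Leeb and J. Porti, \emph{Anosov subgroups: dynamical and geometric characterizations}, Eur. J. Math. 3 (2017).

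\bibitem{KLP2} M. Kapovich, B. Leeb and J. Porti, \emph{Dynamics on flag manifolds: domains of proper discontinuity and cocompactness}, Geom. Topol. 22 (2018).

\bibitem{LL} F. Ledrappier and P. Lessa, \emph{Dimension gap and variational principle for Anosov representations}, arXiv:2310.13465.

\bibitem{LO} M. Lee and H. Oh, \emph{Dichotomy and measures on limit sets of Anosov groups}, arXiv:2203.06794.

\bibitem{MV} F. Mazzoli and G. Viaggi, \emph{Volume, entropy, and diameter in $\mathrm{SO}(p,q+1)$-higher Teichm\"uller spaces}, arXiv:2312.17137.

\bibitem{Mil} J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. 104 (1976).

\bibitem{Mos} G. D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955).

\bibitem{PSW} B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. 27 (2023); arXiv:1910.06627.

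\bibitem{Sam} A. Sambarino, \emph{A report on an ergodic dichotomy}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{Sul1} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem{Sul2} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).

\bibitem{Sul3} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

\bibitem{Tuk} P. Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. 152 (1984).

\end{thebibliography}

\end{document}
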